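\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\SL}{SL}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
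\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}

\begin{document}

\title[Strong approximation on K3 surfaces]{Strong approximation for automorphism groups of K3 surfaces of large Picard number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the automorphism group of a K3 surface of Picard number at least nine, defined over a sufficiently large number field, acts transitively on the points of the surface modulo all but finitely many primes of degree one, once its finitely many finite orbits are removed. Only finitely many N\'eron--Severi lattices have to be excluded. This is the analogue for these surfaces of the strong approximation theorem of Bourgain--Gamburd--Sarnak and Chen for the Markoff equation. It applies to an eleven-dimensional family of quartic surfaces over $\Q$, and it shows that rational points cover all but a bounded number of their points modulo every large prime.
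\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Strong approximation is the principle that a large group of symmetries defined over the integers cannot tell apart the points of a variety modulo a prime, except for reasons that are already visible in characteristic zero. The simplest case is $\SL_2(\Z)$ acting on the plane. The origin is a finite orbit, and the remaining vectors of $\F_p^2$ form a single orbit for every $p$. For linear actions the principle is well understood, since there is an algebraic group whose finite quotients can be studied.

For nonlinear actions much less is known. The model is the Markoff surface $x^2+y^2+z^2=3xyz$ with the group generated by its Vieta involutions and permutations. Baragar conjectured that the nonzero solutions modulo $p$ form one orbit. Bourgain, Gamburd and Sarnak \cite{BGS} proved that there is an orbit which misses only $p^{o(1)}$ points, and that the conjecture holds for most primes. They could not rule out small orbits for every large $p$. This was done by Chen \cite{Chen}, through a congruence for the size of an orbit which is specific to the Markoff equation.

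K3 surfaces are the projective counterpart of the Markoff surface, with pencils of genus one curves in place of pencils of conics. In characteristic zero, Cantat and Dujardin \cite{CD} proved that the finite orbits of a large group of automorphisms are not Zariski dense, apart from Kummer examples. The problem of carrying strong approximation over to K3 surfaces was taken up by Fuchs, Litman, Silverman and Tran \cite{FLST}. For surfaces of degree $(2,2,2)$ in $(\PP^1)^3$ they proved a linking property of fibers, computed the orbits in one family for $p\le113$, and found an orbit whose connectedness cannot be established by the strategy of \cite{BGS}. One difficulty is that the order of a rotation of a conic divides $p\pm1$, whereas the orders of translations of elliptic curves obey no common constraint. We know of no K3 surface in the literature for which a single large orbit, with bounded complement, has been shown to exist for all large primes.

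In this paper we prove this for K3 surfaces of Picard number at least nine, outside finitely many N\'eron--Severi lattices. We use no congruence. Instead we show that an orbit of intermediate size would have to meet more fibers carrying short orbits than there are.

\subsection{Statement of the main result}

Let $X$ be a K3 surface over a number field $k$, and let $\Aut(X)$ be its group of automorphisms defined over $k$. A \emph{translation} of a genus one fibration $\pi:X\to\PP^1$ is an automorphism which acts on every smooth fiber by a translation.

\begin{definition}\label{def:large}
A finitely generated group $\Gamma\subset\Aut(X)$ has \emph{large rank} if there is a genus one fibration $\pi:X\to\PP^1$, defined over $k$, such that:
\begin{enumerate}
\item[(i)] all geometric fibers of $\pi$ are irreducible;
\item[(ii)] $\Gamma$ contains a group $\Lambda\simeq\Z^7$ of translations of $\pi$;
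\item[(iii)] some $g\in\Gamma$ does not preserve the class of a fiber of $\pi$.
\end{enumerate}
\end{definition}

Let $Z\subset X(\bar k)$ be the set of points with finite $\Gamma$-orbit. For all but finitely many primes $\fp$ of $k$, the surface and the action of $\Gamma$ have good reduction. We then write $p$ for the residue characteristic, keep the letter $X$ for the reduced surface, and write $Z_\fp\subset X(\overline\F_p)$ for the reduction of $Z$. Our main result is the following.

\begin{maintheorem}\label{thm:main}
Let $X$ be a K3 surface over a number field $k$ and let $\Gamma\subset\Aut(X)$ have large rank. Then $Z$ is finite, and there is $c>0$ such that, for all but finitely many primes $\fp$:
\begin{enumerate}
\item every $\Gamma$-orbit in $X(\overline\F_p)\setminus Z_\fp$ has at least $c\,p^{16/9}$ points;
\item if $\fp$ has degree one, then $\Gamma$ acts transitively on $X(\F_p)\setminus Z_\fp$.
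\end{enumerate}
\end{maintheorem}

The finiteness of $Z$ also follows from \cite{CD}. Here it is obtained along with (1). The restriction on the degree of $\fp$ cannot simply be dropped: if $X$ and $\Gamma$ come from $\Q$, then $X(\F_p)$ is an invariant subset of $X(\F_{p^2})$. For $k=\Q$ the theorem applies to every large prime.

\subsection{Some applications}

\subsubsection{Surfaces of Picard number at least nine}
Condition (ii) forces the Picard number to be at least nine. Conversely, this is almost always enough.

\begin{corollary}\label{cor:picard}
There is a finite set $\cE$ of lattices with the following property. Let $X$ be a K3 surface over a number field $k$ such that $\NS(X_{\bar k})$ has rank at least $9$ and is not isometric to a member of $\cE$. Then, after a finite extension of $k$, the conclusions of Theorem~\ref{thm:main} hold for $\Gamma=\Aut(X_{\bar k})$.
\end{corollary}

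Bogomolov and Tschinkel \cite{BT} proved that rational points on such surfaces become Zariski dense after a finite extension. We obtain a strong form of this density.

\begin{corollary}\label{cor:points}
Let $X$ be as in Corollary~\ref{cor:picard}. After a finite extension of $k$, the reduction map $X(k)\to X(\F_p)$ is onto for all but finitely many primes $\fp$ of degree one.
\end{corollary}

\subsubsection{Quartics with eight associated nodes}
There are simple examples over $\Q$. Let $q_0,q_1,q_2$ span the net of quadrics through seven general points of $\PP^3(\Q)$, and let $Q$ be a general ternary quadratic form with a rational zero. Here \emph{general} means outside a proper Zariski closed set. The quartic $Q(q_0,q_1,q_2)=0$ has a node at each of the eight base points of the net. These quartics depend on $11$ moduli.

\begin{corollary}\label{cor:quartic}
Let $X$ be the minimal resolution of such a quartic. There is a constant $C$ such that, for every large prime $p$, the reduction of a single $\Aut(X)$-orbit in $X(\Q)$ contains all but at most $C$ points of $X(\F_p)$.
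\end{corollary}

\subsubsection{The case of small Picard number}
A very general surface of degree $(2,2,2)$ has Picard number $3$, and its groups of translations have rank one. Our method does not reach these surfaces, and the following remains open.

\begin{problem}
Does Theorem~\ref{thm:main} hold with $\Z^7$ replaced by $\Z$ in Definition~\ref{def:large}?
\end{problem}

\subsection{An idea of the proof}
As in \cite{BGS}, we move alternately along the fibers of two fibrations, here $\pi$ and $\pi'=\pi\circ g$. Suppose that an orbit meets $n$ fibers of $\pi$. It then also meets exactly $n$ fibers of $\pi'$.
\begin{itemize}
\item Since $\Lambda$ has rank $7$, the orbits of $\Lambda$ have at most $N$ points on only $O(N^{9/7})$ fibers. So most of our $n$ fibers carry orbits of size at least $N\approx n^{7/9}$.
\item Each of these $\Lambda$-orbits is spread over about $N$ fibers of $\pi'$. A bound for the intersection of a curve with a finite subgroup of an abelian surface shows that two of them share few fibers. Together they meet at least about $\min(N^{4/3},p)$ fibers.
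\item Since $\frac79\cdot\frac43>1$, either $n$ is bounded or $n$ is comparable to $p$. Bounded orbits come from characteristic zero.
\item On most fibers over $\F_p$, the image of $\Lambda$ has bounded index in the group of rational points. Hence every large orbit has positive density.
\item Since $X$ is simply connected, two general points are joined by an irreducible curve of three-step chains. The Lang--Weil estimate then connects any two large orbits.
\end{itemize}
The count in the first item is that of Gupta and Murty \cite{GM}. The fourth item follows their treatment of the Lang--Trotter problem on primitive points, and its function field version by Hall and Voloch \cite{HV}. The bound in the second item is an analogue of the one that Corvaja and Zannier \cite{CZ13} proved for tori and that is used in \cite{BGS}. We prove it by adapting Lewko's polynomial proof \cite{Lewko} of the Szemer\'edi--Trotter theorem in arbitrary fields.

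\subsection{Structure of the paper}
In Section~\ref{sec:setting} we fix the setting, count fibers with short orbits and deduce the corollaries from Theorem~\ref{thm:main}. Section~\ref{sec:incidence} contains the intersection bound. In Section~\ref{sec:dichotomy} we use it to prove part (1) of the theorem. Section~\ref{sec:typical} studies the translations of a typical fiber, and Section~\ref{sec:chains} completes the proof of part (2).

\section{Translations along genus one fibrations}\label{sec:setting}

In this section we describe the two fibrations and their reductions, and we give examples of groups of large rank. We refer to \cite{Huy} for standard facts on K3 surfaces.

\subsection{The two fibrations}
Fix $X,\Gamma,\pi,\Lambda,g$ as in Definition~\ref{def:large} and put $\pi'=\pi\circ g$. Write $X_t=\pi^{-1}(t)$ and $X'_t=\pi'^{-1}(t)$. A genus one fibration on a K3 surface has no multiple fiber, so all these curves are integral. By (iii) and the Hodge index theorem,
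\[
D=X_t\cdot X'_a>0 .
\]
Thus every fiber of one fibration maps onto the base of the other with degree $D$. In particular $X_t\cap X'_a$ has at most $D$ points, and no curve is contracted by both $\pi$ and $\pi'$.

Let $S\subset\PP^1$ be the set over which $\pi$ is smooth. Its complement has at most $24$ points. Let $J\to\PP^1$ be the Jacobian fibration of $\pi$. The surface $J$ is again a K3 surface and its fibers are irreducible. For $t\in S$, the elliptic curve $J_t$ acts simply transitively on $X_t$, and hence, through $g$, on $X'_t=g^{-1}(X_t)$. We write both actions additively.

Each $\sigma\in\Lambda$ is the translation by a section $t\mapsto\sigma(t)$ of $J$, whose image we denote by $(\sigma)$. For $\sigma\ne0$, the height formula of \cite{Shioda} reads
\begin{equation}\label{eq:height}
\langle\sigma,\sigma\rangle=4+2\,(\sigma)\cdot(0),
\end{equation}
where $\langle\cdot,\cdot\rangle$ is a positive definite bilinear form on $\Lambda$.

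\subsection{Reduction modulo primes}
After discarding finitely many primes of $k$, we may assume the following. The surfaces $X$ and $J$ have smooth projective models, to which the fibrations and the actions of $\Gamma$ on $X$ and of $\Lambda$ on $J$ extend. All geometric fibers of $\pi$ remain integral. The complement of $S$ extends to a divisor which is \'etale over the base. Over $S$, the model of $J$ is an elliptic scheme and the model of $X$ is a torsor under it. Finally, $p>\max(D,5)$.

\begin{notation}
The letter $\kappa$ denotes either an algebraic closure of the residue field of one of the remaining primes, or $\bar k$. In the second case we put $p=\infty$ and $1/p=0$. We write $a\ll b$ if $a\le Cb$ for a constant $C$ which may depend on $X,\pi,\Lambda,g$, but not on $\kappa$. For $t\in S(\kappa)$ we put
\[
H_t=\{\sigma(t):\sigma\in\Lambda\}\subset J_t(\kappa),\qquad N_t=|H_t|.
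\]
Every $\Lambda$-orbit in $X_t$ has $N_t$ points.
\end{notation}

\begin{lemma}\label{lem:GM}
For every $N\ge1$, the number of $t\in S(\kappa)$ with $N_t\le N$ is $\ll N^{9/7}$.
\end{lemma}

\begin{proof}
Identify $\Lambda$ with $\Z^7$ and let $|\cdot|$ be the maximum norm. Intersection numbers do not change under reduction. For $\sigma\neq0$ we have $(\sigma)\cdot(0)\ge0$, while $(0)^2=-2$. So the sections $(\sigma)$ and $(0)$ remain distinct over $\kappa$, and by \eqref{eq:height} they meet in $\ll|\sigma|^2$ points.

Suppose that $N_t\le N$. More than $N$ elements of $\Z^7$ have all their coordinates in $[0,N^{1/7}]$, so two of them have the same value at $t$. Hence $\sigma(t)=0$ for some $\sigma\neq0$ with $|\sigma|\le N^{1/7}$. There are $\ll N$ such $\sigma$, and each vanishes at $\ll N^{2/7}$ points.
\end{proof}

\subsection{Some examples}\label{sec:examples}
Nothing in this subsection is used in the proof of Theorem~\ref{thm:main}. In the next proof, the passage to an overlattice containing a hyperbolic plane is a known device, used for a similar finiteness statement in \cite{FOY}.

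\begin{proposition}\label{prop:lattices}
There is a finite set $\cE$ of lattices such that every complex projective K3 surface $X$ of Picard number $\rho\geq9$ with $\NS(X)\notin\cE$ has a genus one fibration with irreducible fibers and an automorphism of positive entropy.
\end{proposition}

\begin{proof}
Put $L=\NS(X)$. There are finitely many lattices of rank at most $20$ and bounded determinant, so we may assume that $|\det L|$ is large. As $\rho\ge5$, the lattice $L$ contains a primitive isotropic vector $x$. Define $d(x)>0$ by $x\cdot L=d(x)\Z$, and put $M_x=x^\perp/\Z x$. This lattice is negative definite of rank $\rho-2\ge7$, and $|\det L|=d(x)^2|\det M_x|$.

We first show that $x$ can be chosen with $|\det M_x|\ge|\det L|^{1/3}$. Lift $M_x$ to a complement $M$ of $\Z x$ in $x^\perp$. For each prime $\ell$ dividing $\det L$, the lattice $M\otimes\Z_\ell$ contains a primitive isotropic vector $y_\ell$, and $\det M\in y_\ell\cdot(M\otimes\Z_\ell)$. The projective quadric of isotropic lines of $L$ satisfies weak approximation. Hence there is a primitive isotropic $y\in L$ such that $d(y)$ divides $\det M$. Then $|\det M_y|\ge|\det L|/|\det M_x|^2$, so one of $x$ and $y$ is as required.

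Next we show that the genus of $M=M_x$ contains a lattice $M'$ without vectors of square $-2$. By Siegel's formula \cite{Siegel}, the weighted average over the genus of the number of such vectors is $c_\rho|\det M|^{-1/2}\prod_\ell\alpha_\ell$, where $c_\rho$ depends only on $\rho$ and
\[
\alpha_\ell=\lim_{j\to\infty}\ell^j\operatorname{vol}\{v\in M\otimes\Z_\ell:\ -v^2/2\equiv1 \bmod \ell^j\}.
\]
The volume does not change if $1$ is replaced by the square of a unit. There are at least $\ell^j/8$ such squares modulo $\ell^j$, so $\alpha_\ell\le8$. If $\ell\nmid2\det M$, counting points on a smooth affine quadric gives $\alpha_\ell\le1+\ell^{-3}$. The average is therefore $O(|\det M|^{-1/3})$. It is less than $1$, which gives $M'$.

The even overlattice $L'=L+\Z\,x/d(x)$ is isometric to $U\oplus M$, where $U$ is the hyperbolic plane, and $U\oplus M\simeq U\oplus M'$ by \cite[Corollary 1.13.3]{Nik}. So $L'$, and hence $L$, contains a primitive isotropic vector orthogonal to no vector of square $-2$. Up to sign and the Weyl group this vector is nef, and it is then the class of a fiber of a genus one fibration. All fibers are irreducible, since the components of a reducible fiber have square $-2$.

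By the Shioda--Tate formula, the group of translations of this fibration has rank $\rho-2$, so $\Aut(X)$ is infinite. By \cite{BM,Yu}, only finitely many lattices of rank at least $3$ occur as N\'eron--Severi lattices of K3 surfaces which have infinite automorphism group and no automorphism of positive entropy. We add them to $\cE$.
\end{proof}

\subsubsection{Proof of Corollaries~\ref{cor:picard} and~\ref{cor:points}}
The group $\Gamma=\Aut(X_{\bar k})$ is finitely generated \cite{Sterk}. So it is defined over a finite extension of $k$, and so is the fibration of Proposition~\ref{prop:lattices}. The translations of this fibration form a group of rank $\rho-2\ge7$, and an automorphism of positive entropy fixes no nonzero isotropic class. Thus $\Gamma$ has large rank, which proves Corollary~\ref{cor:picard}.

Enlarge $k$ further, so that $Z\subset X(k)$ and there is a point $x\in X(k)\setminus Z$. For all but finitely many $\fp$, the reduction of $x$ is not in $Z_\fp$. If $\fp$ has degree one, $\Gamma x\cup Z$ then reduces onto $X(\F_p)$. \qed

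\subsubsection{Proof of Corollary~\ref{cor:quartic}}
Let $P_1,\dots,P_8$ be the base points of the net. They are all rational. On the blow-up of $\PP^3$ at these points, the net defines a morphism $\phi$ to $\PP^2$, which maps each exceptional plane isomorphically. Its fibers are the base curves of the pencils in the net. A general net contains no quadric of rank at most $2$, so a fiber which is not integral contains a line. That line meets a third quadric of the net in two base points, so it is one of the lines $P_iP_j$. Hence only finitely many fibers are not integral.

The surface $X$ is the preimage under $\phi$ of the general conic $\{Q=0\}\simeq\PP^1$. It is a smooth anticanonical divisor, hence a K3 surface, and the restriction $\pi$ of $\phi$ has irreducible fibers. The exceptional planes cut out eight disjoint sections. If we take the last one as the origin, the height matrix of the other seven has diagonal entries $4$ and all other entries $2$. It is nonsingular, so these sections generate a group $\Lambda\simeq\Z^7$.

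Projection from the node $P_1$ has degree two and defines an involution $g\in\Aut(X)$. The strict transform of a general line $\ell$ through $P_1$ is mapped isomorphically by $\phi$ onto a line, and $g$ exchanges the two points of $\ell$ lying over the conic. If $g$ preserved the fibration, it would induce a nontrivial involution of the conic, and all the lines $\phi(\ell)$ would pass through the center of that involution. The strict transforms, which are pairwise disjoint and form a two-parameter family, would then all meet one fiber of $\phi$. This is impossible.

So the group generated by $\Lambda$ and $g$ has large rank. A section contains infinitely many rational points, hence one outside $Z$. We apply Theorem~\ref{thm:main} to its orbit. \qed

\section{Curves and finite subgroups of abelian surfaces}\label{sec:incidence}

The goal of this section is the following estimate. In the statement and the proof, implied constants depend only on $\delta$.

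\begin{proposition}\label{prop:incidence}
Let $A$ be an abelian surface over an algebraically closed field of characteristic $p$, where $p=\infty$ stands for characteristic zero. Let $L$ be an ample line bundle with $L^2=2$, and let $C\subset A$ be an irreducible curve of geometric genus at least $2$ with $L\cdot C\le\delta$. Then every finite subgroup $G$ of points of $A$ satisfies
\[
|C\cap G|\ll|G|^{1/3}+|G|/p .
\]
\end{proposition}

We follow the plan of \cite{Lewko}, with the translates of $C$ in the role of lines. We lift these translates to a threefold and pass a surface of small degree through the lifts. This surface is then highly ramified along one curve for almost every point of $G$.

\subsection{Proof of Proposition~\ref{prop:incidence}}
Put $n=|G|$ and $m=|C\cap G|$. We may assume that $m$ is larger than a constant depending on $\delta$. Let $\nu:B\to C$ be the normalization, and let $\gamma\ge2$ be the genus of $B$. By adjunction and the Hodge index theorem,
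\[
2\le 2\gamma-2\le C^2\le\delta^2/2 .
\]
The translations which preserve $C$ act freely on $B$, so there are fewer than $\gamma$ of them. Any other translate of $C$ meets $C$ in at most $C^2$ points. Counting pairs of points of $C\cap G$ according to their difference gives $m^2\le C^2n+\gamma m$, so that
\begin{equation}\label{eq:trivial}
m\ll n^{1/2}.
\end{equation}

\subsubsection{First step: interpolation}
Let $e=\lfloor m/4\rfloor$, and let $M$ be a line bundle of degree $e$ on $B$. Then $h^0(M)\ge e/2$. Let $d=\lceil Kn/m\rceil$, where $K\geq1$ is a constant chosen below. On $A\times B$ consider the map $\mu(y,b)=y+\nu(b)$ and the line bundle
\[
\cL=\mu^*L^{d}\otimes\mathrm{pr}_2^*M .
\]
Since $(\mu,\mathrm{pr}_2)$ is an automorphism of $A\times B$, we have $h^0(\cL)\ge d^2e/2$.

The threefold $A\times B$ is partitioned into the curves $\{h\}\times B$, and also into the curves
\[
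V_z=\mu^{-1}(z)=\{(z-\nu(b),b):b\in B\},\qquad z\in A .
\]
Every effective divisor has nonnegative degree on both kinds of curves. The degree of $\cL$ is at most $d\delta+e$ on the first kind, and it is $e$ on the second.

By \eqref{eq:trivial} we have $e\ll n/m\le d$. Vanishing on all the curves $\{h\}\times B$ with $h\in G$ therefore imposes at most $n(d\delta+e+1)\ll nd$ linear conditions on a section of $\cL$. On the other hand $d^2e/2\geq Knd/10$. We fix $K$ so large that a nonzero section satisfies all the conditions.

We have $d\delta+e\ll n/m$. If $d\delta+e\ge p$, this gives $m\ll n/p$ and we are done. From now on we assume that
\begin{equation}\label{eq:separable}
d\delta+e<p .
\end{equation}
The zero set of our section is $(W_0\times B)\cup W$. Here $W_0\subset A$ is a reduced curve, possibly empty, and $W$ is the reduced union of the components which dominate $A$. We have
\begin{equation}\label{eq:degrees}
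W_0\cdot(z-C)\le e,\qquad W\cdot V_z\le e .
\end{equation}
Let $s$ be a section of $\cO(W)$ with divisor $W$.

\subsubsection{Second step: high order of vanishing}
Call $z\in G$ \emph{good} if the curve $z-C$ is not contained in $W_0$. Since $C^2>0$, the first inequality in \eqref{eq:degrees} shows that $W_0$ contains at most $e$ translates of $-C$. So at most $\gamma e$ points of $G$ are not good. By \eqref{eq:trivial}, at least $n/2$ are good.

Fix a good $z$. The $m$ points $h=z-c$ with $c\in C\cap G$ belong to $G$, and at most $e$ of them lie on $W_0$. For each of the others, $\{h\}\times B\subset W$. Consider the map
\[
\theta:B\times B\to A\times B,\qquad\theta(b_0,b)=(z-\nu(b_0),b).
\]
It sends the diagonal $\Delta$ isomorphically onto $V_z$, and $\theta^*s$ vanishes on at least $m-e$ curves $\{b_0\}\times B$.

Suppose that $\theta^*s$ is not identically zero, and let $j$ be its order along $\Delta$. The effective divisor $\operatorname{div}(\theta^*s)-j\Delta$ does not contain $\Delta$, and it meets $\Delta$ in at least $m-e$ points. Since $\Delta^2=2-2\gamma$, we obtain from \eqref{eq:degrees} that
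\[
m-e\le e+j(2\gamma-2).
\]
In all cases, then, $\theta^*s$ vanishes along $\Delta$ to order at least $j_0=\lceil m/(4\gamma)\rceil$.

\subsubsection{Third step: counting ramification}
The derivative $\partial s$ of $s$ in the direction of $B$ is a well defined section of $\cO(W)\otimes\mathrm{pr}_2^*\Omega_B$ over $W$. Let $R\subset W$ be its zero scheme. Each component of $W$ has degree at most $d\delta+e$ over $A$. By \eqref{eq:separable} it is generically \'etale over $A$, so $\partial s$ does not vanish identically on it. Hence $R$ is a curve, cut out locally by two equations.

The degree of the cycle $[R]$ over $B$ is $W_b^2$, where $W_b$ is the restriction of $W$ to a general $A\times\{b\}$. The divisor $W_b$ is part of an effective divisor numerically equivalent to $dL$, and effective divisors on an abelian surface are nef. So $W_b^2\le2d^2$.

Let $z$ be good, and let $\cO_1$ be the local ring of $A\times B$ at the generic point of $V_z$. Since $\nu$ is birational, $\theta^*$ maps $\cO_1$ onto the local ring $\cO_2$ of $B\times B$ at the generic point of $\Delta$. This is a discrete valuation ring. In a local trivialization, $\theta^*s$ has valuation at least $j_0$. The function $\theta^*(\partial s)$ is the derivative of $\theta^*s$ in the second variable, so it has valuation at least $j_0-1$. Thus $\cO_1/(s,\partial s)$ has length at least $j_0-1$. In other words, $V_z$ appears in $[R]$ with multiplicity at least $j_0-1$.

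The curves $V_z$ are distinct and have degree one over $B$. Therefore
\[
\frac n2\,(j_0-1)\le2d^2 .
\]
This gives $nm\ll n^2/m^2$, that is, $m\ll n^{1/3}$. \qed

\section{A dichotomy for finite orbits}\label{sec:dichotomy}

We now begin the proof of Theorem~\ref{thm:main}. In this section we work over $\kappa$ and show that there are no orbits of intermediate size.

\subsection{Pairs of fibers}
For $t,t'\in S(\kappa)$, consider the curve
\[
C_{t,t'}=\{(x,x')\in X_t\times X_{t'}:\pi'(x)=\pi'(x')\}.
\]
Both of its projections are finite and flat of degree $D$.

\begin{lemma}\label{lem:genus}
Let $t\in S(\kappa)$. For all but at most $2D+1$ values of $t'\in S(\kappa)$, every irreducible component of $C_{t,t'}$ has geometric genus at least $2$.
\end{lemma}

\begin{proof}
All the maps between curves in this proof have degree at most $D<p$, so they are separable. By the Riemann--Hurwitz formula, $\pi'|_{X_t}$ is ramified at some point $x_0$. Put $a=\pi'(x_0)$. The curve $X'_a$ is integral of arithmetic genus one. It has at most one singular point, and the map induced by $\pi$ on its normalization has at most $2D$ ramification points. So, for all but $2D+1$ values of $t'$, the curves $X_{t'}$ and $X'_a$ meet transversally. This means that $\pi'|_{X_{t'}}$ is \'etale over $a$.

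Fix such a $t'$ and a component $C$ of $C_{t,t'}$. It maps onto $X_t$, so it contains a point $(x_0,x')$. At this point $C_{t,t'}\to X_t$ is \'etale, so $C$ is smooth there and $C\to\PP^1$ is ramified. As $X_{t'}\to\PP^1$ is \'etale at $x'$, the map $C\to X_{t'}$ is ramified. A ramified cover of a curve of genus one has genus at least $2$.
\end{proof}

\subsection{The dichotomy}

\begin{proposition}\label{prop:dichotomy}
There are constants $n_0$ and $c_0>0$, independent of $\kappa$, with the following property. Let $\cO\subset X(\kappa)$ be a finite $\Gamma$-orbit and put $n=|\pi(\cO)|$. Then either $n\le n_0$, or
\[
n\ge c_0\,p\qquad\text{and}\qquad|\cO|\ge c_0\,n^{16/9}.
\]
In particular, $n\le n_0$ when $\kappa=\bar k$.
\end{proposition}

\begin{proof}
Assume that $n$ is large. Let $N=c_1n^{7/9}$, where $c_1>0$ is a small constant. By Lemma~\ref{lem:GM}, the set
\[
T=\{t\in\pi(\cO)\cap S(\kappa):N_t>N\}
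\]
has at least $n/2$ elements. For each $t\in T$, choose a $\Lambda$-orbit $Y_t\subset\cO\cap X_t$. These sets are disjoint, so $|\cO|\geq nN/2\gg n^{16/9}$.

Let $\nu_t$ be the image under $\pi'$ of the uniform probability measure on $Y_t$. It is supported on $\pi'(\cO)=\pi(g\cO)=\pi(\cO)$, a set of $n$ points. For the scalar product of $\ell^2(\pi(\cO))$ we have
\[
\langle\nu_t,\nu_{t'}\rangle=\frac{|C_{t,t'}\cap(Y_t\times Y_{t'})|}{N_tN_{t'}} .
\]
This is always at most $D/N$.

If $t'$ is not one of the exceptions of Lemma~\ref{lem:genus}, we can do better. Choose origins in $Y_t$ and $Y_{t'}$. Then $X_t\times X_{t'}$ becomes an abelian surface, and $Y_t\times Y_{t'}$ becomes a finite subgroup of order $N_tN_{t'}>N^2$. Let $L$ be the product principal polarization. The curve $C_{t,t'}$ has at most $D$ components, each of degree at most $2D$ with respect to $L$. Proposition~\ref{prop:incidence} gives
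\[
\langle\nu_t,\nu_{t'}\rangle\ll N^{-4/3}+1/p .
\]
The average of the $\nu_t$ is a probability measure on $n$ points. By the Cauchy--Schwarz inequality,
\[
\frac1n\le\frac1{|T|^2}\sum_{t,t'\in T}\langle\nu_t,\nu_{t'}\rangle
\ll N^{-4/3}+\frac1p+\frac1{nN}\ll n^{-28/27}+\frac1p .
\]
For large $n$ this forces $n\gg p$.
\end{proof}

\subsection{Proof of part (1) of Theorem~\ref{thm:main}}\label{sec:partone}
Call an orbit \emph{small} if it meets at most $n_0$ fibers of $\pi$. It then meets at most $n_0$ fibers of $\pi'$, so it has at most $Dn_0^2$ points. Let $\Gamma_1$ be the intersection of all subgroups of $\Gamma$ of index at most $Dn_0^2$. Since $\Gamma$ is finitely generated, $\Gamma_1$ is a normal subgroup of finite index. It fixes every point of every small orbit.

Let $\mathcal Z$ be the closed subset of the model of $X$ which is fixed by $\Gamma_1$. By Proposition~\ref{prop:dichotomy}, every finite orbit in $X(\bar k)$ is small, so $\mathcal Z(\bar k)=Z$. Choose a nonzero $\sigma\in\Lambda\cap\Gamma_1$. The fixed points of $\sigma$ lie in finitely many fibers of $\pi$, and those of $g^{-1}\sigma g\in\Gamma_1$ lie in finitely many fibers of $\pi'$. Hence $Z$ is finite.

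After we discard finitely many more primes, $\mathcal Z$ is the closure of its generic fiber. All small orbits in $X(\overline\F_p)$ are then contained in $Z_\fp$. By Proposition~\ref{prop:dichotomy}, every orbit outside $Z_\fp$ meets at least $c_0p$ fibers of $\pi$ and has $\gg p^{16/9}$ points. \qed

\section{Translations of a typical fiber}\label{sec:typical}

From now on $\fp$ has degree one. For $t\in S(\F_p)$, the group $H_t$ is contained in $J_t(\F_p)$, which has between $p/2$ and $2p$ elements when $p$ is large. The goal of this section is to show that $H_t$ usually has bounded index.

\begin{proposition}\label{prop:typical}
For every $\eps>0$ there is an integer $m\geq1$ such that, if $p$ is large enough, all but at most $\eps p$ points $t\in\PP^1(\F_p)$ belong to $S$ and satisfy
\[
mJ_t(\F_p)\subset H_t .
\]
\end{proposition}

Lemma~\ref{lem:GM} takes care of the fibers on which the index is very large. For the others we count points on a family of covers of $S$.

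\subsection{The Kummer covers}
Let $q$ be a prime power. Over the primes not dividing $q$, consider the locally constant sheaf $\mathcal V_q$ on $S$ with stalks
\[
\mathcal V_{q,t}=\{(y,\sigma)\in J_t\times\Lambda:\ qy=\sigma(t)\}\big/\{(\sigma(t),q\sigma):\sigma\in\Lambda\}.
\]
It is free of rank $9$ over $\Z/q$, and it is an extension of $\Lambda/q\Lambda$ by $J[q]$. Let $S_q\to S$ be the finite \'etale cover whose geometric fiber over $t$ consists of the homomorphisms $\lambda:\mathcal V_{q,t}\to\Z/q$ that map $J_t[q]$ onto $\Z/q$. Its degree is at most $q^9$.

We need a result of Corvaja and Zannier \cite{CZ21} on the monodromy of elliptic logarithms. It is restated as Theorem 1.1 in \cite{Trop}.

\begin{theorem}[\cite{CZ21}]\label{thm:CZ}
Let $\sigma$ be a non-torsion section of a non-isotrivial elliptic scheme over a complex curve. The periods by which a logarithm of $\sigma$ changes, when it is continued along the loops that act trivially on the period lattice, form a group isomorphic to $\Z^2$.
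\end{theorem}

\begin{lemma}\label{lem:monodromy}
Over $\C$, every connected component of $S_q$ has degree $\gg q^3$ over $S$. The implied constant does not depend on $q$.
\end{lemma}

\begin{proof}
Fix a base point $t$. Let $P\simeq\Z^2$ be the period lattice of $J_t$, let $\sigma_1,\dots,\sigma_7$ be a basis of $\Lambda$, and let $w_i$ be a logarithm of $\sigma_i(t)$. The group
\[
V=\{(w,\sigma)\in\operatorname{Lie}(J_t)\times\Lambda:\ \exp w=\sigma(t)\}
\]
is the direct sum of $P$ and the span of the elements $v_i=(w_i,\sigma_i)$. The map $(w,\sigma)\mapsto(\exp(w/q),\sigma)$ identifies $V/qV$ with $\mathcal V_{q,t}$, compatibly with monodromy. So we must show that a homomorphism $\lambda:V\to\Z/q$ with $\lambda(P)=\Z/q$ has $\gg q^3$ conjugates under monodromy.

Suppose first that $J$ is not isotrivial. The monodromy on $P$ then has finite index in $\SL_2(\Z)$, so $\lambda|_P$ has $\gg q^2$ conjugates. By Theorem~\ref{thm:CZ}, the loops acting trivially on $P$ shift $v_1$ by all the elements of a fixed subgroup of finite index of $P$. These loops do not change $\lambda|_P$, and they give $\gg q$ values to $\lambda(v_1)$. This yields $\gg q^3$ conjugates.

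Suppose now that $J$ is isotrivial. It becomes a product $E\times S'$ over a finite \'etale Galois cover $S'\to S$. The Galois group acts on $E$ by automorphisms fixing the origin, and it acts nontrivially because $J$ is a K3 surface. A section of $J$ which is constant over $S'$ is a fixed point of this action, so it is torsion. Hence $\Lambda$ embeds in $\operatorname{Hom}(\operatorname{Jac}(\overline{S'}),E)$, where $\overline{S'}$ is the smooth completion of $S'$.

Since $\operatorname{End}(E)$ has rank at most $2$, three of the $\sigma_i$, say $\sigma_1,\sigma_2,\sigma_3$, are independent over $\operatorname{End}(E)$. They define a surjection $\operatorname{Jac}(\overline{S'})\to E^3$. The loops in $S'$ therefore shift $(v_1,v_2,v_3)$ by all the elements of a fixed subgroup of finite index of $P^3$. This gives $\gg q^3$ values to $(\lambda(v_1),\lambda(v_2),\lambda(v_3))$.
\end{proof}

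\begin{lemma}\label{lem:count}
Let $q$ be a prime power not divisible by $p$. The number of $t\in S(\F_p)$ such that $q$ divides the exponent of $J_t(\F_p)/H_t$ is
\[
\ll p/q^2+q\sqrt p .
\]
\end{lemma}

\begin{proof}
The cover $S_q\to S$ is finite \'etale over the local ring of $\fp$, whose fraction field has characteristic zero, and the complement of $S$ is \'etale over this ring. By Abhyankar's lemma and the specialization theorem for the tame fundamental group \cite[Expos\'e XIII]{SGA1}, the reduction of $S_q$ is tamely ramified, and its geometric components have the same degrees as over $\C$. By Lemma~\ref{lem:monodromy} there are $\ll q^6$ of them. By the Riemann--Hurwitz formula, the sum of their genera is $\ll q^9$. Only the components defined over $\F_p$ have rational points, so Weil's bound gives
\begin{equation}\label{eq:weil}
|S_q(\F_p)|\ll q^6p+q^9\sqrt p .
\end{equation}

Let $t$ be as in the statement, and let $F$ denote Frobenius. There are at least $q/2$ surjective homomorphisms $\chi:J_t(\F_p)\to\Z/q$ which vanish on $H_t$. By Lang's theorem, the Kummer map $qy\mapsto Fy-y$ is an isomorphism
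\[
J_t(\F_p)/qJ_t(\F_p)\longrightarrow J_t[q]/(F-1)J_t[q].
\]
So each $\chi$ corresponds to a surjection $\lambda_\chi:J_t[q]\to\Z/q$ such that $\lambda_\chi(Fy-y)=\chi(qy)$ whenever $qy$ is rational.

Let $\lambda$ be any of the $q^7$ extensions of $\lambda_\chi$ to $\mathcal V_{q,t}$. For $v=(y,\sigma)$ we have
\[
\lambda(Fv-v)=\lambda_\chi(Fy-y)=\chi(\sigma(t))=0 .
\]
Thus $\lambda$ is fixed by Frobenius. It follows that $S_q$ has at least $q^8/2$ rational points over $t$, and we conclude by \eqref{eq:weil}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:typical}}
By Lemma~\ref{lem:GM}, all but $\ll p^{90/91}$ points $t\in\PP^1(\F_p)$ belong to $S$ and satisfy $N_t>p^{10/13}$. For these points, $J_t(\F_p)/H_t$ has at most $2p^{3/13}$ elements.

Let $M$ be a large integer. If the exponent of this group does not divide $M!$, it is divisible by a prime power $q$ with $M<q\le2p^{3/13}$, and such a $q$ is smaller than $p$. By Lemma~\ref{lem:count}, the number of these $t$ is
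\[
\ll\sum_{M<q\le2p^{3/13}}\Big(\frac p{q^2}+q\sqrt p\Big)\ll\frac pM+p^{25/26}.
\]
It suffices to take $M$ large in terms of $\eps$, and $m=M!$. \qed

\section{Connecting the large orbits}\label{sec:chains}

In this section we finish the proof of Theorem~\ref{thm:main} by joining any two orbits outside $Z_\fp$. It is essential that the number of steps does not depend on the integer $m$ of Proposition~\ref{prop:typical}. We will see that three steps are enough.

\subsection{The variety of chains}
Let $X^\circ=\pi^{-1}(S)\cap\pi'^{-1}(S)$ and fix an integer $m\ge1$.

\begin{definition}
An \emph{$m$-chain} is a tuple $(x_0,h_1,h_2,h_3)$ such that
\begin{align*}
x_1&=x_0+mh_1,&&h_1\in J_{\pi(x_0)}\ \text{acting on the fiber of $\pi$},\\
x_2&=x_1+mh_2,&&h_2\in J_{\pi'(x_1)}\ \text{acting on the fiber of $\pi'$},\\
x_3&=x_2+mh_3,&&h_3\in J_{\pi(x_2)}\ \text{acting on the fiber of $\pi$},
\end{align*}
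where $x_0,x_1,x_2\in X^\circ$. We say that the chain \emph{joins} $x_0$ to $x_3$.
\end{definition}

The $m$-chains form an open subset $\cC$ of a tower of three smooth elliptic fibrations over $X^\circ$. So $\cC$ is smooth and geometrically irreducible of dimension $5$. The use of Stein factorizations of families of chains in the next proof is familiar from the theory of rationally connected varieties; compare \cite{Kollar}.

\begin{lemma}\label{lem:chains}
In characteristic zero, the generic fiber of the map $\cC\to X\times X$ given by $(x_0,x_3)$ is a geometrically irreducible curve.
\end{lemma}

\begin{proof}
We work over $\C$. By constructibility, it is enough to fix an arbitrary $x_0\in X^\circ$ and prove the corresponding statement for the endpoint map $\cC_3\to X$, where $\cC_3$ is the smooth irreducible threefold of chains starting at $x_0$. Let $\cC_2\subset\cC_3$ be the surface $\{h_3=0\}$. It dominates $X$, because $\pi'$ is not constant on the fiber of $\pi$ through $x_0$.

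Let $f:Y\to X$ be the normalization of $X$ in the algebraic closure of $\C(X)$ in $\C(\cC_3)$. The morphism $f$ is finite, and we must show that it is an isomorphism. Since $\cC_3$ is normal, the endpoint map factors through a morphism $\cC_3\to Y$. The image of $\cC_2$ contains a dense open subset of $Y$.

For general $t$, the scheme $f^{-1}(X_t)$ is a smooth curve, and each of its components $Y_0$ contains the image of some chain in $\cC_2$. Let $h_3$ vary in this chain. We obtain a morphism $J_t\to Y_0$ whose composition with $f$ is $h_3\mapsto x_2+mh_3$. This composition is \'etale, so $Y_0\to X_t$ is \'etale. Hence $f$ is \'etale over a general fiber of $\pi$.

Similarly, for general $a$, each component $Y_0'$ of the smooth curve $f^{-1}(X'_a)$ contains the image of some chain in $\cC_2$. This time let $h_2$ vary, keeping $h_3=0$. We obtain a rational map $J_a\dashrightarrow Y'_0$, which extends to a morphism, and whose composition with $f$ is the \'etale map $h_2\mapsto x_1+mh_2$. Hence $f$ is also \'etale over a general fiber of $\pi'$.

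A curve in the branch locus of $f$ would thus be contracted by both $\pi$ and $\pi'$, and there is no such curve. By purity of the branch locus, $f$ is \'etale. Since $X$ is simply connected, $f$ is an isomorphism.
\end{proof}

Lemma~\ref{lem:chains} remains true over a nonempty open subset of the model of $X\times X$. The Lang--Weil estimate \cite{LW} then gives the following, where the implied constants depend on $m$.

\begin{lemma}\label{lem:LW}
If $p$ is large enough in terms of $m$, then all but $O_m(p^3)$ pairs of points of $X(\F_p)$ are joined by $p+O_m(\sqrt p)$ $m$-chains defined over $\F_p$.
\end{lemma}

\subsection{Proof of part (2) of Theorem~\ref{thm:main}}

\subsubsection{First step: large orbits have positive density}
Apply Proposition~\ref{prop:typical} with $\eps=c_0/2$, and let $m_1$ be the resulting integer. Let $\cO$ be an orbit in $X(\F_p)\setminus Z_\fp$. By Section~\ref{sec:partone}, it meets at least $c_0p$ fibers of $\pi$. On at least $c_0p/2$ of them, it contains an orbit of the group $m_1J_t(\F_p)$, which has at least $p/(2m_1^2)$ elements. Therefore
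\begin{equation}\label{eq:density}
|\cO|\ge\eta p^2,\qquad\text{where }\eta=c_0/(4m_1^2).
\end{equation}
The constant $\eta$ does not depend on $\fp$ or on $\cO$.

\subsubsection{Second step: choice of $m$}
Apply Proposition~\ref{prop:typical} again, now with $\eps=\eta^2/100$. Let $m$ be the resulting integer, and let $T\subset\PP^1(\F_p)$ be the exceptional set, so that $|T|\le\eps p$. Call an $m$-chain over $\F_p$ \emph{bad} if one of $\pi(x_0)$, $\pi'(x_1)$, $\pi(x_2)$ belongs to $T$.

A chain is determined by any one of the points $x_0,x_1,x_2$ together with $h_1,h_2,h_3$. The points and the elements $h_i$ all range over smooth curves of genus one, and each such curve has at most $2p$ rational points. So the number of bad chains is at most
\[
3\cdot\eps p\cdot(2p)^4=48\eps p^5<\eta^2p^5/2 .
\]

\subsubsection{Ending the proof}
Let $\cO_1$ and $\cO_2$ be orbits in $X(\F_p)\setminus Z_\fp$. The integer $m$ is now fixed. By \eqref{eq:density} and Lemma~\ref{lem:LW}, if $p$ is large, at least $\eta^2p^5/2$ chains over $\F_p$ join a point of $\cO_1$ to a point of $\cO_2$. One of them is not bad. For this chain we have
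\[
mh_1\in H_{\pi(x_0)},\qquad mh_2\in H_{\pi'(x_1)},\qquad mh_3\in H_{\pi(x_2)} .
\]
Hence $x_1\in\Lambda x_0$, $x_2\in g^{-1}\Lambda g\,x_1$ and $x_3\in\Lambda x_2$. Thus $x_0$ and $x_3$ lie in the same $\Gamma$-orbit, and $\cO_1=\cO_2$. This completes the proof of Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{FLST24}

\bibitem[BGS16]{BGS} J.~Bourgain, A.~Gamburd and P.~Sarnak, \emph{Markoff triples and strong approximation}, C. R. Math. Acad. Sci. Paris 354 (2016); and \emph{Markoff surfaces and strong approximation: 1}, arXiv:1607.01530.

\bibitem[BM22]{BM} S.~Brandhorst and G.~Mezzedimi, \emph{Borcherds lattices and K3 surfaces of zero entropy}, preprint (2022).

\bibitem[BT00]{BT} F.~Bogomolov and Y.~Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. 4 (2000).

\bibitem[CD24]{CD} S.~Cantat and R.~Dujardin, \emph{Finite orbits for large groups of automorphisms of projective surfaces}, Compos. Math. 160 (2024).

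\bibitem[Che24]{Chen} W.~Chen, \emph{Nonabelian level structures, Nielsen equivalence, and Markoff triples}, Ann. of Math. 199 (2024).

\bibitem[CZ13]{CZ13} P.~Corvaja and U.~Zannier, \emph{Greatest common divisors of $u-1$, $v-1$ in positive characteristic and rational points on curves over finite fields}, J. Eur. Math. Soc. 15 (2013).

\bibitem[CZ21]{CZ21} P.~Corvaja and U.~Zannier, \emph{Unramified sections of the Legendre scheme and modular forms}, J. Geom. Phys. 166 (2021).

\bibitem[FLST24]{FLST} E.~Fuchs, M.~Litman, J.~H.~Silverman and A.~Tran, \emph{Orbits on K3 surfaces of Markoff type}, Exp. Math. 33 (2024); arXiv:2201.12588.

\bibitem[FOY25]{FOY} K.~Fujiwara, K.~Oguiso and X.~Yu, \emph{On K3 surfaces with hyperbolic automorphism groups}, arXiv:2507.13726.

\bibitem[GM86]{GM} R.~Gupta and M.~R.~Murty, \emph{Primitive points on elliptic curves}, Compositio Math. 58 (1986).

\bibitem[Huy16]{Huy} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

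\bibitem[HV06]{HV} C.~Hall and J.~F.~Voloch, \emph{Towards Lang--Trotter for elliptic curves over function fields}, Pure Appl. Math. Q. 2 (2006).

\bibitem[Kol00]{Kollar} J.~Koll\'ar, \emph{Fundamental groups of rationally connected varieties}, Michigan Math. J. 48 (2000).

\bibitem[Lew26]{Lewko} M.~Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem[LW54]{LW} S.~Lang and A.~Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. 76 (1954).

\bibitem[Nik80]{Nik} V.~V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980).

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Shi90]{Shioda} T.~Shioda, \emph{On the Mordell--Weil lattices}, Comment. Math. Univ. St. Pauli 39 (1990).

\bibitem[Sie35]{Siegel} C.~L.~Siegel, \emph{\"Uber die analytische Theorie der quadratischen Formen}, Ann. of Math. 36 (1935).

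\bibitem[Ste85]{Sterk} H.~Sterk, \emph{Finiteness results for algebraic K3 surfaces}, Math. Z. 189 (1985).

\bibitem[Tro23]{Trop} F.~Tropeano, \emph{Monodromy of double elliptic logarithms}, arXiv:2305.08748.

\bibitem[Yu22]{Yu} X.~Yu, \emph{K3 surface entropy and automorphism groups}, arXiv:2211.07526.

\end{thebibliography}

\end{document}
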